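# The length and shape of the three-dimensional polyelectrolyte

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Brownian path of duration $T$ in $\mathbb R^3$ with Coulomb self-repulsion of strength $\beta$ is asymptotically a straight rod of length $T(2\beta\log T)^{1/3}$. The logarithmic factor was predicted by de Gennes, Pincus, Velasco and Brochard in 1976. We also obtain the next two terms of the length, three terms of the free energy, and a large deviation principle for the shape, with O'Hara's renormalized Coulomb energy as rate function. The proof expands the stochastic control problem that represents the free energy.

**Keywords.** Polyelectrolyte, self-repelling Brownian motion, Boué–Dupuis formula, $\Gamma$-convergence, knot energy.

## 1. Introduction

The polyelectrolyte measure of length $T$ is the probability measure
$$
\nu_T(dB)=\frac1{Z_T}\exp\Big(-\beta\int_0^T\!\!\int_0^T\frac{ds\,dt}{|B_t-B_s|}\Big)\,\mathbb P(dB).
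$$
Here $\beta>0$, $\mathbb P$ is the law of a standard Brownian motion in $\mathbb R^3$ started at $0$, and $Z_T$ is the normalization. It describes a flexible, uniformly charged polymer without screening. The size of the polymer is measured by its end-to-end distance $|B_T|$ or by its radius
$$
R_T=\Big(\frac1{T^2}\int_0^T\!\!\int_0^T|B_t-B_s|^2\,ds\,dt\Big)^{1/2}.
$$

De Gennes, Pincus, Velasco and Brochard [7] predicted that the size is of order $\beta^{1/3}T(\log T)^{1/3}$; see also [3, (2.5) and (2.14)]. Our purpose is to prove this law, with its constant and its first corrections, and to determine the shape of the polymer.

We use the representation of the free energy as the value of a stochastic control problem, due to Föllmer [6] and Boué–Dupuis [4]. Two techniques for such problems are taken from the work of Barashkov–Gubinelli [2] on $\Phi^4_3$: divergent terms are absorbed into the quadratic cost scale by scale, and the limit is identified by $\Gamma$-convergence.

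Let $c_0=\gamma_{\mathrm E}+\log2$, where $\gamma_{\mathrm E}$ is Euler's constant. Our main result is the following.

**Theorem 1.** *Fix $\beta>0$ and let $T\to\infty$. Under $\nu_T$:*

1. *The path $x\mapsto B_{xT}/\big(T(2\beta\log T)^{1/3}\big)$ converges in law in $C([0,1];\mathbb R^3)$ to $x\mapsto x\Theta$, where $\Theta$ is uniform on the unit sphere.*
2. *With $\Lambda_T=\log T+\frac23\log(2\beta\log T)$, we have in probability*
$$
\frac{|B_T|^3}{2\beta T^3}-\Lambda_T\to c_0-3,\qquad
\frac{(\sqrt6\,R_T)^3}{2\beta T^3}-\Lambda_T\to c_0-\frac83 .
$$

Theorem 3 in Section 7 is a more precise statement, which gives the distance between any two points of the chain.

By scaling, the model has only one parameter. For large $\beta T^{3/2}$, define $L\ge2$ by $L^{3/2}/\log L=2\beta T^{3/2}$, and put
$$
\ell=\log L,\qquad v=(2\beta\ell)^{1/3},\qquad \xi(x)=\frac{B_{xT}}{vT}.\tag{1}
$$
Then $L=v^2T$, and $\ell=\Lambda_T+o(1)$ for fixed $\beta$. For $\gamma\in C([0,1];\mathbb R^3)$ set
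$$
I(\gamma)=\iint_{0<x<y<1}\Big(\frac1{|\gamma(y)-\gamma(x)|}-\frac1{y-x}\Big)dx\,dy
$$
if $\gamma$ is $1$-Lipschitz and $\gamma(0)=0$, and $I(\gamma)=\infty$ otherwise. This is the version for arcs of O'Hara's knot energy with exponent one [10].

**Theorem 2.** *Let $L\to\infty$. The coupling $\beta$ may depend on $T$.*

1. *With the universal constant $\sigma^2$ defined in Lemma 12,*
$$
-\log Z_T=L\Big(\frac32+\frac{c_0-1}{\ell}-\frac{c_2+o(1)}{\ell^2}\Big),\qquad
c_2=\frac16\Big((c_0-3)^2+4-\frac{\pi^2}3\Big)+\frac{\sigma^2}2 .
$$
2. *Under $\nu_T$, the path $\xi$ satisfies a large deviation principle in $C([0,1];\mathbb R^3)$ with speed $L/\ell$ and good rate function $I$.*

Bending the whole polymer thus changes the free energy only by a fraction of order $1/\ell$. This is the main difficulty: the leading term of the free energy does not detect the shape.

As an application we obtain the cost of closing the polymer into a ring.

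**Corollary 1.** *The upper and lower limits of $(\ell/L)\log\nu_T(|\xi(1)|<\varepsilon)$ as $L\to\infty$ both tend to $-1-\log(2/\pi)$ as $\varepsilon\downarrow0$.*

The physical theory rests on Flory-type arguments and Gaussian trial measures, and is reviewed in [3]. It also predicts that the chain is less stretched near its ends [5], which Theorem 3 confirms. To our knowledge, the best previous rigorous result is that of Li and Mueller [9]. They prove that
$$
c\,\beta^{1/3}T(\log T)^{-2/3}\le R_T\le C\beta^{1/3}T(\log T)^{1/3}
$$
with probability tending to one, together with an upper bound of the correct order for $-\log Z_T$. Theorem 1 closes this gap of a factor $\log T$. We do not study the fluctuations around the rod.

Section 2 introduces the control problem. Section 3 treats pairs of distant times, which already determine the leading free energy, and Section 4 treats the remaining pairs. Section 5 proves coercivity. We deduce the large deviation principle in Section 6 and the second order results in Section 7. The deterministic and Gaussian estimates used along the way are proved in Sections 8 and 9, independently of the rest.

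**Conventions.** We write $g=1/\ell$ and always take $L$ large. Constants are absolute unless stated otherwise. The letter $e$ denotes a fixed unit vector. For $s<t$ we put $\tau=t-s$ and
$$
X_{st}=X_t-X_s,\qquad \bar u_{st}=\frac1\tau\int_s^tu_r\,dr,\qquad \operatorname{Var}_{st}(u)=\frac1\tau\int_s^t|u_r-\bar u_{st}|^2dr .
$$
The indices are often omitted. For processes with one or two time indices,
$$
\langle h\rangle=\frac1L\,\mathbb E\int_0^Lh_t\,dt,\qquad \|h\|^2=\langle|h|^2\rangle,\qquad [h]_\tau=\frac1L\,\mathbb E\int_0^{L-\tau}h_{s,s+\tau}\,ds .
$$

## 2. The control problem

By Brownian scaling and (1), the law of $X_t=vB_{t/v^2}$, $0\le t\le L$, under $\nu_T$ is
$$
\mu(dX)=Z_T^{-1}\exp(-gH(X))\,\mathbb P(dX),\qquad H(X)=\iint_{0<s<t<L}\frac{ds\,dt}{|X_{st}|},
$$
and $\xi(x)=X_{xL}/L$. Let $\mathcal W=-L^{-1}\log Z_T$.

A *control* consists of a filtered probability space, an $(\mathcal F_t)$-Brownian motion $W$, and a progressively measurable process $u$ with $\|u\|<\infty$. Its path and its cost are
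$$
X_t=W_t+\int_0^tu_r\,dr,\qquad F(u)=\frac12\|u\|^2+\frac gL\,\mathbb E H(X).
$$

We use two known facts about relative entropy. The law $\rho$ of a controlled path satisfies $\operatorname{Ent}(\rho|\mathbb P)\le\frac L2\|u\|^2$ [8, Proposition 1]. Conversely, every $\rho$ of finite entropy is the law of a controlled path for which equality holds ([6]; see [8, Theorem 2]).

**Lemma 1.**

1. *If $\rho$ is the law of a controlled path, then $\operatorname{Ent}(\rho|\mu)\le L(F(u)-\mathcal W)$.*
2. *If $\mu(A)>0$, there is a control with $X\in A$ almost surely and $L(F(u)-\mathcal W)=-\log\mu(A)$.*

*In particular, $\mathcal W=\min F$.*

*Proof.* We have $\operatorname{Ent}(\rho|\mu)=\operatorname{Ent}(\rho|\mathbb P)+g\int H\,d\rho-L\mathcal W$, which gives the first claim. For the second, take $\rho=\mu(\cdot|A)$. It has bounded density with respect to $\mathbb P$, and $\operatorname{Ent}(\rho|\mu)=-\log\mu(A)$. ∎

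Put
$$
F_1=\tfrac32+(c_0-1)g,\qquad F_2=F_1-c_2g^2 .
$$
We first test deterministic drifts. The constant drift is the trial measure used in [7, 9].

**Lemma 2.** *We have $F(e)=F_1+O(1/L)$. If $I(\gamma)<\infty$ and $u_t=\gamma'(t/L)$, then $F(u)\le F(e)+gI(\gamma)$.*

*Proof.* By Lemma 10,
$$
F(e)=\frac12+g\int_0^L\Big(1-\frac\tau L\Big)\mathbb P(\chi_1^2\le\tau)\frac{d\tau}\tau=\frac12+g(\ell+c_0-1)+O(1/L).
$$
The same lemma shows that $|z|^{-1}-\mathbb E|W_\tau+z|^{-1}$ decreases with $|z|$. Hence, for $|z|\le\tau$,
$$
\mathbb E|W_\tau+z|^{-1}-\mathbb E|W_\tau+\tau e|^{-1}\le|z|^{-1}-\tau^{-1}.
$$
Take $z=L(\gamma(t/L)-\gamma(s/L))$, integrate over $s<t$, and use $|u|\le1$. ∎

From now on we only consider controls with $\|u\|\le2$. This holds whenever $F(u)\le2$.

## 3. Long range

We separate pairs of times at the scale $M=\ell^6$. For a given control define
$$
a_{st}=\frac{|X_{st}|}\tau,\qquad \psi(a)=\frac1a-\frac32+\frac{a^2}2,\qquad q_{st}=\frac12\operatorname{Var}_{st}(u)+\psi(a_{st}).
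$$
We have
$$
\psi(a)=(a-1)^2\Big(\frac12+\frac1a\Big)=\frac32(a-1)^2+\frac{(1-a)^3}a,\qquad \psi''\ge1.\tag{2}
$$
In particular $q\ge0$. Positivity of $\psi$ expresses the convexity of $1/|x|$ as a function of $|x|^2$, which is also used in [1, 9]. We apply it at each time scale and keep the remainder. Set
$$
\mathcal Q=g\int_M^L[q]_\tau\frac{d\tau}\tau,\qquad S=\int_0^M\big[|X_{st}|^{-1}\big]_\tau\,d\tau .
$$

We also need the weight
$$
m(r)=\iint_{\substack{0<s<r<t<L\\ \tau\ge M}}\frac{ds\,dt}{\tau^2}=\int_M^L\frac{\min(\tau,r,L-r,L-\tau)}{\tau^2}\,d\tau .
$$
Direct integration gives
$$
\langle m\rangle=\ell-\log M-1+\frac ML,\qquad m(r)=1+\log\frac{r(L-r)}{LM}\quad(M\le r\le L-M).\tag{3}
$$
Let $\partial=[0,\sqrt L]\cup[L-\sqrt L,L]$. Bounding the minimum by $\tau$, and on $\partial$ by $\min(\tau,\sqrt L)$, we get
$$
\tfrac12\mathbf 1_\partial\le1-gm\le1.\tag{4}
$$

**Lemma 3.** *Every control satisfies*
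$$
F(u)=\tfrac12+g\langle m\rangle+\tfrac12\big\langle(1-gm)(|u|^2-1)\big\rangle+\mathcal Q+gS+O(g^4).
$$

*Proof.* Since $a=|\bar u+W_{st}/\tau|$ and $[|\bar u|^2]_\tau\le\|u\|^2$, the Cauchy–Schwarz inequality gives
$$
\big[\,\big|a^2-|\bar u|^2\big|\,\big]_\tau\lesssim\tau^{-1/2},\qquad\tau\ge1.\tag{5}
$$
By the definition of $q$,
$$
\frac\tau{|X_{st}|}=\frac32-\frac12\overline{|u|^2}+q+\frac12\big(|\bar u|^2-a^2\big).
$$
Apply $[\cdot]_\tau$ and integrate against $g\,d\tau/\tau$ over $[M,L]$. The pairs with $\tau\ge M$ therefore contribute
$$
\tfrac32g\langle m\rangle-\tfrac g2\langle m|u|^2\rangle+\mathcal Q+O(gM^{-1/2})
$$
to $F(u)$. Adding $\frac12\|u\|^2+gS$ proves the claim. ∎

Dropping nonnegative terms gives $F(u)\ge\frac32g\langle m\rangle-O(g^4)$, and so $\mathcal W\to\frac32$. To see the shape we must also evaluate $gS$.

## 4. Short range

We expand $S$ around a Brownian motion with locally constant drift. The direction of this drift will be chosen from the past, so that the reference process stays conditionally Gaussian.

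Choose $K\in[\ell^{20},2\ell^{20}]$ with $L/K$ an integer, and call $J_k=[kK,(k+1)K)$ the *blocks*. An *axis* is a process $n$ which on each $J_k$ equals an $\mathcal F_{kK}$-measurable unit vector. Given an axis, write
$$
u=n+w .
$$
Then $\|w\|\le3$. Let $\mathcal P$ be the set of pairs $s<t$ that lie in the same block and have $\tau<M$. Define
$$
Y_{st}=W_{st}+\tau n_s,\qquad \Phi_r=\iint_{\mathcal P}\mathbf 1_{s<r<t}\frac{Y_{st}}{|Y_{st}|^3}\,ds\,dt .
$$
Thus $\Phi_r$ is the short range force across time $r$.

Call $r\in J_k$ *interior* if it is at distance at least $M$ from both ends of $J_k$. Set
$$
f_r=\mathbb E[\Phi_r|\mathcal F_r]-\mathbb E[\Phi_r|\mathcal F_{kK}]
$$
at interior times, and $f_r=0$ otherwise. At an interior time, $f_r$ is a measurable function of $n_r$ and of the increments of $W$ on $[r-M,r]$. It is centered for each fixed value of $n_r$. By this and Lemma 12,
$$
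\mathbb E|f_r|^2\lesssim1,\qquad\|f\|^2=\sigma^2+o(1),\qquad\langle f\cdot n\rangle=0,\qquad\mathbb E|\bar f_{st}|^2\lesssim M/\tau,\tag{6}
$$
uniformly in the axis. The last bound holds because $\mathbb E[f_r\cdot f_{r'}]=0$ when $|r-r'|\ge M$.

Finally, introduce the profile
$$
p(x)=\tfrac13\big(\log(x(1-x))+c_0-1\big).
$$
Let $\varphi(r)$ be the value of $p$ at the point of $[g^8,1-g^8]$ nearest to $r/L$. Then
$$
|\varphi|\lesssim\log\ell,\qquad\operatorname{Lip}(\varphi)\lesssim\ell^8/L,\qquad\|\varphi-p(\cdot/L)\|\to0.\tag{7}
$$
On $[0,1]$, the function $\log(x(1-x))$ has mean $-2$ and variance $4-\pi^2/3$. Hence
$$
c_2=\frac32\int_0^1p^2+\frac{\sigma^2}2.\tag{8}
$$

**Lemma 4.** *Put $\mathcal L=g\langle(3\varphi n+f)\cdot w\rangle$ and $\mathcal C=\mathcal Q+\frac14\langle\mathbf 1_\partial|w|^2\rangle$. For every control and every axis,*
$$
F(u)\ge F_1+\mathcal C-\mathcal L-Cg\log\ell\,\|w\|^{5/4}-Cg^3.\tag{9}
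$$
*If $n\equiv e$ and $|w|\le Ag$ for a fixed constant $A$, then also*
$$
F(u)\le F_1+\mathcal Q-\mathcal L+o(g^2).\tag{10}
$$

*Proof.* On $\mathcal P$ we have $X_{st}=Y_{st}+h_{st}$, where $h_{st}=\int_s^tw$. Write
$$
\frac1{|X_{st}|}=\frac1{|Y_{st}|}-\frac{Y_{st}\cdot h_{st}}{|Y_{st}|^3}+\mathcal R(Y_{st},h_{st}),
$$
and apply $L^{-1}\mathbb E\iint_{\mathcal P}$ to each term.

**Step 1.** Given $\mathcal F_{kK}$, the reference process on $J_k$ is a Brownian motion with a constant unit drift. By Lemma 10, the first term contributes
$$
\int_0^M\Big(1-\frac\tau K\Big)\mathbb P(\chi_1^2\le\tau)\frac{d\tau}\tau=\log M+c_0+O(g^6).
$$

**Step 2.** The second term contributes $-\langle w\cdot\Phi\rangle$. Here Fubini's theorem is justified by (18). The same estimate bounds the contribution of non-interior times by $C(M/K)^{1/2}\log M=O(g^6)$.

Since $w$ is adapted, we may replace $\Phi_r$ by $\mathbb E[\Phi_r|\mathcal F_r]$. At interior times Lemma 10 gives
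$$
\mathbb E[\Phi_r|\mathcal F_{kK}]=\big(\log M+c_0-2+O(1/M)\big)n_r .
$$
The second term therefore contributes
$$
-(\log M+c_0-2)\langle n\cdot w\rangle-\langle f\cdot w\rangle+O(g^6).
$$

**Step 3.** By Lemma 8, $\mathcal R(y,h)\ge-C|h|^{5/4}|y|^{-9/4}$. Consider the pairs with $\tau\in[b,2b]$, where $b=2^{-j}M$ and $j\ge1$. Extend $w$ by zero after time $L$. Then
$$
|h_{st}|\le2b\,\omega_s,\qquad\omega_s=\frac1{2b}\int_s^{s+2b}|w|,\qquad\|\omega\|\le\|w\| .
$$
First integrate in $t$. Then use Hölder's inequality for $L^{-1}ds\otimes\mathbb P$ with exponents $8/5$ and $8/3$, together with (15). These pairs contribute at least
$$
-Cb^{5/4}\|w\|^{5/4}\min(b^{-1/8},b^{-5/4}).
$$
The sum over $j$ is at least $-C\log M\,\|w\|^{5/4}$.

**Step 4.** Pairs outside $\mathcal P$ contribute positively to $S$ and can be dropped. Insert Steps 1–3 into Lemma 3, and use $|u|^2-1=2n\cdot w+|w|^2$.

By (3), the constant terms sum to $F_1+O(g^4)$. The coefficient of $n_r\cdot w_r$ is
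$$
1-gm(r)-g(\log M+c_0-2).
$$
Again by (3), this equals $-3g\varphi(r)$ outside a set of measure $2g^8L$. On that set the difference is bounded, so the replacement costs $O(g^4)$. Finally, (4) gives $\frac12\langle(1-gm)|w|^2\rangle\ge\frac14\langle\mathbf 1_\partial|w|^2\rangle$. This proves (9).

**Step 5.** Suppose now that $n\equiv e$ and $|w|\le Ag$, and let constants depend on $A$. We bound from above the three terms for which only lower bounds were used.

- By (3) and (4), $\langle(1-gm)|w|^2\rangle\lesssim g^3\log\ell$.
- By (17), $\mathbb E|X_{st}|^{-1}\lesssim1/\tau$. So the pairs outside $\mathcal P$ contribute $O(M/K)$ to $S$.
- By Lemma 8 and (17), the contribution of $\mathcal R$ to $S$ is at most
$$
C\int_0^M(g\tau)^{5/4}\min(\tau^{-9/8},\tau^{-9/4})\,d\tau\lesssim g^{5/4}\log\ell .
$$

Each of them changes $F$ by $o(g^2)$, which proves (10). ∎

## 5. Bounds

We now choose the axis so that $\mathcal C$ controls the other terms of (9).

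**Lemma 5.** *Every control has an axis for which $\|w\|^2\lesssim\mathcal C+g^3$.*

*Proof.* For an interval $J$ with endpoints $s<t$, put
$$
d(J)=\min_{|z|=1}\int_J|u-z|^2=\tau\big(\operatorname{Var}_{st}(u)+(|\bar u_{st}|-1)^2\big).
$$
If $J$ contains disjoint intervals $J'_i$, then $d(J)\ge\sum_id(J'_i)$. By (2),
$$
d(J)/\tau\lesssim q_{st}+|W_{st}|^2/\tau^2.\tag{11}
$$

Take $n=e$ on $J_0$. On $J_{k+1}$ let $n$ be the direction of $\int_{J_k}u$, or $e$ if this integral vanishes. This vector attains $d(J_k)$. Compare it in $L^2(J_k)$ with a vector attaining $d(J_k\cup J_{k+1})$. Since the blocks have equal length, the triangle inequality gives
$$
\int_{J_{k+1}}|w|^2\le9\,d(J_k\cup J_{k+1}).
$$

The interval $[L^{1/4},L^{1/3}]$ has mass $1/12$ for $g\,d\tau/\tau$. It thus contains a $\tau$ with $[q]_\tau\le12\mathcal Q$. If $J_{k+1}\not\subset\partial$, then
$$
J_k\cup J_{k+1}\subset[s,s+\tau]\subset[0,L]
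$$
for a set of $s$ of measure at least $\tau/2$. For fixed $s$, the sum of $d(J_k\cup J_{k+1})$ over all such $k$ is at most $2d([s,s+\tau])$. Consequently
$$
\int_{[0,L]\setminus\partial}|w|^2\le\frac{36}\tau\int_0^{L-\tau}d([s,s+\tau])\,ds .
$$
By (11), $\|w\|^2\lesssim\langle\mathbf 1_\partial|w|^2\rangle+\mathcal Q+L^{-1/4}$. ∎

All lower bounds below use this axis.

**Corollary 2.** *For every $\delta\in(0,1)$ there is $C_\delta$ such that every control satisfies*
$$
F(u)\ge F_1+(1-\delta)\,\mathcal C-C_\delta g^2 .
$$
*In particular, $\mathcal W=F_1+O(g^2)$.*

*Proof.* By (6) and (7), $|\mathcal L|\lesssim g\|w\|$. For $\eta>0$, Young's inequality gives
$$
g\|w\|+g\log\ell\,\|w\|^{5/4}\le\eta\|w\|^2+C_\eta\big(g^2+(g\log\ell)^{8/3}\big).
$$
Insert this in (9) and apply Lemma 5 with $\eta$ small. The last claim follows from Lemmas 1 and 2. ∎

## 6. Gamma convergence

In this section we identify $I$ as the limit of the functionals $(F-F_1)/g$. Lemma 2 provides the recovery sequences, and Corollary 2 leads to the liminf inequality.

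*Proof of Theorem 2(2).* The integrand of $I$ is nonnegative on $1$-Lipschitz curves. By Fatou's lemma and the Arzelà–Ascoli theorem, the sublevel sets of $I$ are compact.

**Step 1 (open sets).** Let $O$ be open, and let $\gamma\in O$ with $I(\gamma)<\infty$. Let $\rho$ be the law of the path with drift $\gamma'(\cdot/L)$. Then $\rho(\xi\in O)\to1$. Lemmas 1 and 2 and Corollary 2 give
$$
\operatorname{Ent}(\rho|\mu)\le gL\,(I(\gamma)+o(1)).
$$
Every event $A$ satisfies $-\rho(A)\log\mu(A)\le\operatorname{Ent}(\rho|\mu)+\log2$. Hence
$$
\liminf\,(gL)^{-1}\log\mu(\xi\in O)\ge-I(\gamma).
$$

**Step 2 (closed sets).** Let $A$ be closed. Suppose that $-(gL)^{-1}\log\mu(\xi\in A)\to b<\infty$ along a sequence $L\to\infty$. We must find $\gamma\in A$ with $I(\gamma)\le b$.

Lemma 1 gives controls with $\xi\in A$ almost surely and $F(u)=F_1+(b+o(1))g$. By Corollary 2 and Lemma 5,
$$
\mathcal Q\le(b+o(1))g,\qquad\|w\|^2\lesssim(1+b)g .
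$$
Consider the nonnegative random variables
$$
G=\iint_{y-x\ge M/L}\frac{q_{xL,yL}}{y-x}\,dx\,dy,\qquad N=\frac1L\int_0^L|w|^2+\frac1L\sup_{t\le L}|W_t| .
$$
Since $\mathbb EG=\mathcal Q/g$, we have $\mathbb E[G+g^{-1/2}N]\le b+o(1)$. For each $L$ we can therefore select a sample point in such a way that
$$
\xi\in A,\qquad G\le b+o(1),\qquad N\to0 .
$$

At these sample points, $\xi$ is uniformly close to the $1$-Lipschitz curve $x\mapsto L^{-1}\int_0^{xL}n$. Along a subsequence it converges to a $1$-Lipschitz curve $\gamma\in A$.

Fix $x<y$ and put $\alpha=|\gamma(y)-\gamma(x)|/(y-x)$. Because $N\to0$, on the interval $[xL,yL]$ we have
$$
\overline{|u|^2}\to1,\qquad|\bar u|\to\alpha,\qquad a\to\alpha .
$$
It follows that
$$
q_{xL,yL}\to\tfrac12(1-\alpha^2)+\psi(\alpha)=\frac1\alpha-1\in[0,\infty].
$$
Fatou's lemma now gives $I(\gamma)\le b$. ∎

*Proof of Theorem 1(1).* We have $I(\gamma)=0$ exactly when $\gamma(x)=xz$ for a unit vector $z$. Since $I$ is good, the distance from $\xi$ to this set of segments tends to zero in probability. By rotation invariance, the direction of $\xi(1)$ is uniform. Finally, $\ell/\log T\to1$. ∎

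*Proof of Corollary 1.* Since $I$ is good, both limits tend to $-\min\{I(\gamma):\gamma(1)=0\}$. We compute this minimum by the Fourier argument of [1]. Extend $\gamma$ periodically. Parseval's identity and $|\sin k\theta|\le|k||\sin\theta|$ give
$$
\int_0^1|\gamma(x+h)-\gamma(x)|^2dx\le\pi^{-2}\sin^2(\pi h).
$$
By Jensen's inequality,
$$
I(\gamma)\ge\lim_{\eta\downarrow0}\Big(\int_\eta^{1/2}\frac{\pi\,dh}{\sin\pi h}-\int_\eta^{1-\eta}\frac{1-h}h\,dh\Big)=1+\log\frac2\pi .
$$
A circle of length one gives equality. ∎

## 7. Second order

At order $g^2$ the linear term $\mathcal L$ matters. We complete the square against $[q]_\tau$ separately at each scale between
$$
\tau_1=\ell^{12}\quad\text{and}\quad\tau_2=g^{12}L .
$$
The scales above $\tau_2$ are kept to control bending. Put
$$
\Delta(\tau)=\big[(a_{st}-1-g\varphi(s))^2\big]_\tau .
$$

**Lemma 6.** *Uniformly over controls with $F(u)\le F_1+g^2$, we have $\|w\|\lesssim g$ and*
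$$
F(u)\ge F_2+\frac g4\int_{\tau_1}^{\tau_2}\Delta(\tau)\frac{d\tau}\tau+g\int_{\tau_2}^L[q]_\tau\frac{d\tau}\tau-o(g^2).
$$

*Proof.* Corollary 2 and Lemma 5 give $\mathcal Q+\|w\|^2\lesssim g^2$. Thus $\mathcal L=O(g^2)$, and (9) implies
$$
F(u)\ge F_1+\mathcal Q-\mathcal L-o(g^2).\tag{12}
$$
Fix $\tau\in[\tau_1,\tau_2]$. For any process $h$,
$$
\big|\langle h\rangle-[\bar h]_\tau\big|\le\big\langle|h|\,\mathbf 1_{[0,\tau]\cup[L-\tau,L]}\big\rangle .
$$
By Cauchy–Schwarz, (6) and (7), this is $O(g^6)$ both for $h=\varphi\,n\cdot w$ and for $h=f\cdot u$.

**Step 1 (the mean force).** Averaging $2n\cdot w=|u|^2-1-|w|^2$ over $[s,t]$ gives
$$
\overline{n\cdot w}-(a-1)=\tfrac12(a-1)^2+\tfrac12\operatorname{Var}(u)+\tfrac12(|\bar u|^2-a^2)-\tfrac12\overline{|w|^2}.
$$
By (2) and (5), the absolute value of the right side has $[\cdot]_\tau$-average at most $[q]_\tau+Cg^2$. By (7), $\varphi$ varies by $O(g^4)$ on $[s,t]$. Hence
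$$
3g\langle\varphi\,n\cdot w\rangle\le\big[3g\varphi(s)(a-1)\big]_\tau+Cg\log\ell\,\big([q]_\tau+g^2\big).
$$
For $|\theta|\le\frac12$ we have $\psi(1+\theta)=\frac32\theta^2+O(|\theta|^3)$ and $\psi'(1+\theta)=3\theta+O(\theta^2)$. Since $\psi''\ge1$, it follows that for all $a>0$,
$$
\psi(a)-3\theta(a-1)\ge-\tfrac32\theta^2+\tfrac14(a-1-\theta)^2-C|\theta|^3 .
$$
We use this with $\theta=g\varphi(s)$.

**Step 2 (the fluctuating force).** By (6), $\langle f\cdot w\rangle=\langle f\cdot u\rangle$. On $[s,t]$ write $u=(u-\bar u)+\bar u$. Then
$$
g\,\overline{f\cdot u}\le\tfrac12\operatorname{Var}(u)+\tfrac12g^2\overline{|f|^2}+g|\bar f||\bar u| .
$$
Since $M/\tau\le g^6$, (6) gives
$$
g\langle f\cdot w\rangle\le\big[\tfrac12\operatorname{Var}(u)\big]_\tau+\tfrac12\sigma^2g^2+o(g^2).
$$

**Step 3.** Combining both steps with (7) and (8), we get, uniformly in $\tau$,
$$
(1+Cg\log\ell)[q]_\tau-\mathcal L\ge-c_2g^2+\tfrac14\Delta(\tau)-o(g^2).
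$$
Integrate against $g\,d\tau/\tau$ over $[\tau_1,\tau_2]$. The total mass is $1-24g\log\ell$, and both $\mathcal Q$ and $\mathcal L$ are $O(g^2)$. So (12) gives the claim. ∎

**Lemma 7.** *We have $\mathcal W\le F_2+o(g^2)$.*

*Proof.* Fix a Lipschitz function $h:[0,1]\to\mathbb R$ and a number $N>0$. In the setting of Lemma 12, fix also a bounded, centered, $\mathbb R^3$-valued function $\mathsf k$ of $(W_s)_{-N\le s\le0}$. Constants in this proof may depend on these choices. Put
$$
k_t=\mathbf 1_{t\ge N}\,\mathsf k\big((W_{t+s}-W_t)_{-N\le s\le0}\big),\qquad n\equiv e,\qquad w_t=g\big(h(t/L)e+k_t\big).
$$

Let $\tau\ge M$. Comparing $u$ on $[s,t]$ with the constant $(1+gh(s/L))e$ gives
$$
\mathbb E\operatorname{Var}_{st}(u)\le g^2\big(\mathbb E|\mathsf k|^2+C\tau/L\big).
$$
Since $\mathbb E|\bar k|^2\lesssim1/\tau$, we also have
$$
\|a-1\|_{L^2(\mathbb P)}\le g|h(s/L)|+C(g^3+g\tau/L).
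$$
Moreover $\|a-1\|_{L^6(\mathbb P)}\lesssim g$, and $\|1/a\|_{L^2(\mathbb P)}\lesssim1$ by (17). So the cubic term in (2) has expectation $O(g^3)$. Integrating these bounds, we find
$$
\mathcal Q\le g^2\Big(\frac32\int_0^1h^2+\frac12\mathbb E|\mathsf k|^2\Big)+O(g^3).
$$
Since $f$ and $k$ are centered, (7) and Lemma 12 give
$$
\mathcal L=g^2\Big(3\int_0^1ph+\mathbb E[\mathsf f\cdot\mathsf k]+o(1)\Big).
$$
By (8) and (10),
$$
\mathcal W\le F_2+g^2\Big(\frac32\int_0^1(h-p)^2+\frac12\mathbb E|\mathsf k-\mathsf f|^2+o(1)\Big).
$$
The first error can be made arbitrarily small by density. The same is true of the second: condition $\mathsf f$ on $(W_s)_{-N\le s\le0}$ with $N$ large, truncate, and recenter. ∎

Lemma 7, together with Lemma 6 applied to an optimal control, gives $\mathcal W=F_2+o(g^2)$. This proves Theorem 2(1). The two positive terms left in Lemma 6 determine the distances along the chain.

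**Theorem 3.** *Let*
$$
D=\sup_{0\le x\le y\le1}\Big|\,|\xi(y)-\xi(x)|-\int_x^y\big(1+gp(z)\big)dz\,\Big| .
$$
*There is $c>0$ such that, for every $\varepsilon\in(0,1]$ and all $L\ge L_0(\varepsilon)$,*
$$
\nu_T(D\ge\varepsilon/\ell)\le\exp(-c\,\varepsilon^2L/\ell^2).
$$

*Proof.* Fix $\delta\in(0,1]$ and take $L$ large depending on $\delta$. We show that every control with $F(u)\le F_2+\delta g^2$ satisfies
$$
\mathbb ED\le C\sqrt\delta\,g.\tag{13}
$$
By Lemma 6, there is $\tau_*\in[\tau_1,\tau_2]$ such that
$$
\Delta(\tau_*)\lesssim\delta g^2,\qquad\int_{\tau_2}^L[q]_\tau\frac{d\tau}\tau\lesssim\delta g .
$$

**Step 1 (a global direction).** Let $U$ be the average of $u$ on $[L/4,3L/4]$. Lemma 9, rescaled to $[0,L]$, gives
$$
\big\langle\mathbf 1_{[\tau_2,L-\tau_2]}|u-U|^2\big\rangle\lesssim\delta g .
$$
Let $\Theta=U/|U|$, or $\Theta=e$ if $U=0$. Since $\Theta$ is a unit vector nearest to $U$, we have $|u-\Theta|\le2|u-U|+|w|$. Near the ends we use $|u-\Theta|\le2+|w|$ instead. Thus $\|u-\Theta\|^2\lesssim\delta g$.

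Every $z\in\mathbb R^3$ satisfies $0\le|z|-\Theta\cdot z\le\frac12|z-\Theta|^2$. Therefore
$$
\Big|\,|X_{st}|-\int_s^t\Theta\cdot u\,\Big|\le|W_{st}|+\frac12\int_s^t|u-\Theta|^2.\tag{14}
$$

**Step 2 (the speed).** Use (14) on intervals of length $\tau_*$. Together with the bound on $\Delta(\tau_*)$ and (7), it gives
$$
\big[\,|\Theta\cdot\bar u_{st}-1-gp(s/L)|\,\big]_{\tau_*}\lesssim\sqrt\delta\,g .
$$
For every interval $J\subset[0,L]$,
$$
\Big|\int_Ju-\int_{J\cap[0,L-\tau_*]}\bar u_{s,s+\tau_*}\,ds\Big|\le\Big(3\tau_*\int_0^L|u|^2\Big)^{1/2}.
$$
Indeed, both terms integrate $u$ against weights in $[0,1]$, and the weights agree outside a set of measure $3\tau_*$. Since $\tau_*/L\le g^{12}$, it follows that
$$
\frac1L\,\mathbb E\sup_J\Big|\int_J\big(\Theta\cdot u_r-1-gp(r/L)\big)dr\Big|\lesssim\sqrt\delta\,g .
$$
One more application of (14), with $\mathbb E\sup_{t\le L}|W_t|\lesssim\sqrt L$, proves (13).

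**Step 3.** We may assume $C\ge1$ in (13). Take $\delta=\varepsilon^2/(4C^2)$, and suppose that $\mu(D\ge\varepsilon g)>\exp(-\delta g^2L/2)$. Lemmas 1 and 7 then give a control with $F(u)\le F_2+\delta g^2$ and $D\ge\varepsilon g$ almost surely. This contradicts (13). ∎

*Proof of Theorem 1(2).* Elementary integration gives
$$
\int_0^1p=\frac{c_0-3}3,\qquad\int_0^1z(1-z)p(z)\,dz=\frac1{18}\Big(c_0-\frac83\Big).
$$
By Theorem 3, with errors that are $o(g)$ in probability,
$$
|\xi(1)|=1+\tfrac g3(c_0-3)+o(g)
$$
and
$$
\frac{6R_T^2}{(vT)^2}=12\iint_{x<y}|\xi(y)-\xi(x)|^2dx\,dy=1+12g\int_0^1z(1-z)p(z)\,dz+o(g).
$$
Raise these to the powers $3$ and $3/2$ respectively. Then use $v^3=2\beta\ell$ and $\ell=\Lambda_T+o(1)$. ∎

## 8. Analytic estimates

**Lemma 8.** *For $y\ne0$ let $\mathcal R(y,h)=|y+h|^{-1}-|y|^{-1}+y\cdot h/|y|^3$. Then*
$$
-C\frac{|h|^{5/4}}{|y|^{9/4}}\le\mathcal R(y,h)\le C|h|^{5/4}\Big(\frac1{|y|^{9/4}}+\frac1{|y+h|^{9/4}}\Big).
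$$

*Proof.* If $|h|\le|y|/2$, Taylor's formula gives $|\mathcal R|\lesssim|h|^2|y|^{-3}$, which suffices. Otherwise
$$
|y|^{-1}+|h||y|^{-2}\lesssim|h|^{5/4}|y|^{-9/4}.
$$
In this case we also have $|y+h|\le3|h|$, so that $0\le|y+h|^{-1}\lesssim|h|^{5/4}|y+h|^{-9/4}$. ∎

**Lemma 9.** *Let $u\in L^2([0,1];\mathbb R^3)$, let $U$ be its average on $[\frac14,\frac34]$, and let $0<\eta\le\frac14$. Then*
$$
\int_\eta^{1-\eta}|u-U|^2\lesssim\iint_{y-x\ge\eta}\frac{\operatorname{Var}_{xy}(u)}{y-x}\,dx\,dy .
$$

*Proof.* By symmetry it suffices to bound the integral over $[\eta,\frac34]$. Put $A_0=[\frac14,\frac34]$ and $A_j=[2^{-j-2},2^{-j}]$ for $j\ge1$. Keep only the intervals of length at least $\eta$; they cover $[\eta,\frac34]$. Let $U_j$ be the average of $u$ on $A_j$, and put $V_j=\int_{A_j}|u-U_j|^2$.

Write $A_j=[\alpha,\alpha']$. On the rectangle $x\in(\alpha/2,\alpha)$, $y\in(\alpha',\alpha'+\alpha)$, we have $y-x\asymp\alpha$ and $\operatorname{Var}_{xy}(u)\ge V_j/(y-x)$. These rectangles are disjoint. Hence $\sum_jV_j$ is bounded by a constant times the right side.

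The overlap $A_j\cap A_{j+1}$ has length $2^{-j-2}$, so $|U_{j+1}-U_j|^2\lesssim2^j(V_j+V_{j+1})$. Therefore
$$
2^{-j/2}|U_j-U|\lesssim\sum_{i\le j}2^{-(j-i)/2}V_i^{1/2}.
$$
Young's convolution inequality gives $\sum_j2^{-j}|U_j-U|^2\lesssim\sum_jV_j$. The claim follows by summing $\int_{A_j}|u-U|^2=V_j+|A_j||U_j-U|^2$. ∎

## 9. Stochastic estimates

In this section $Y_\tau=W_\tau+\tau e$, and $\chi_k^2$ is a chi-squared variable with $k$ degrees of freedom. We write $\|\cdot\|_r$ for the norm of $L^r(\mathbb P)$.

**Lemma 10.** *For $z\neq0$ we have $\mathbb E|W_\tau+z|^{-1}=|z|^{-1}\mathbb P(\chi_1^2\le|z|^2/\tau)$. For $M\ge2$,*
$$
\int_0^M\mathbb E\frac1{|Y_\tau|}\,d\tau=\log M+c_0+O(1/M),
$$
$$
\int_0^M\tau\,\mathbb E\frac{Y_\tau}{|Y_\tau|^3}\,d\tau=\big(\log M+c_0-2+O(1/M)\big)e .
$$

*Proof.* Newton's theorem for the radial law of $W_\tau$ gives
$$
\mathbb E\frac1{|W_\tau+z|}=\mathbb E\frac1{\max(|W_\tau|,|z|)},\qquad
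\mathbb E\frac{W_\tau+z}{|W_\tau+z|^3}=\frac z{|z|^3}\,\mathbb P(|W_\tau|\le|z|).
$$
The first claim follows by radial integration. The two integrands are then $\mathbb P(\chi_1^2\le\tau)/\tau$ and $e\,\mathbb P(\chi_3^2\le\tau)/\tau$. Finally,
$$
\int_0^M\mathbb P(\chi_k^2\le\tau)\frac{d\tau}\tau=\mathbb E\log_+\frac M{\chi_k^2}=\log M-\mathbb E\log\chi_k^2+O(1/M),
$$
where $\mathbb E\log\chi_1^2=-c_0$ and $\mathbb E\log\chi_3^2=2-c_0$. ∎

The variable $|Y_\tau|^{-9/4}$ is not square integrable, but integration in time gives it three moments.

**Lemma 11.** *We have*
$$
\Big\|\int_b^{2b}|Y_\tau|^{-9/4}d\tau\Big\|_3\lesssim\min(b^{-1/8},b^{-5/4}),\qquad b>0,\tag{15}
$$
$$
\Big\|\int_b^{2b}|Y_\tau|^{-9/4}\mathbf 1_{|Y_\tau|\le b/2}\,d\tau\Big\|_3\lesssim\exp(-b/24),\qquad b\ge1.\tag{16}
$$
*If $w$ is progressively measurable and $|w|\le1/10$, then*
$$
\mathbb E\Big|Y_\tau+\int_0^\tau w\Big|^{-9/4}\lesssim\min(\tau^{-9/8},\tau^{-9/4}).\tag{17}
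$$

*Proof.* Put $E(\tau,R)=\mathbb E\big[|Y_\tau|^{-11/4}\mathbf 1_{|Y_\tau|\le R}\big]$. The Gaussian density gives
$$
E(\tau,\infty)\lesssim\tau^{-11/8},\qquad E(\tau,\tau/2)\lesssim\exp(-\tau/8)\quad(\tau\ge1).
$$
The Green operator $G$ of $Y$ has kernel
$$
\frac{\exp\big(e\cdot(y-x)-|y-x|\big)}{2\pi|y-x|}\le\frac1{|y-x|}.
$$
Hence $G(|\cdot|^{-\alpha})(x)\le C_\alpha|x|^{2-\alpha}$ for $2<\alpha<3$. For $V(y)=|y|^{-9/4}\mathbf 1_{|y|\le R}$ this gives $GV\lesssim|x|^{-1/4}$ and $G(V\,GV)\lesssim|x|^{-1/2}$. Ordering the three times and using the Markov property twice, we get
$$
\mathbb E\Big(\int_b^{2b}V(Y_\tau)\,d\tau\Big)^3\le6\int_b^{2b}\mathbb E\big[V(Y_\tau)\,G(V\,GV)(Y_\tau)\big]d\tau\lesssim\int_b^{2b}E(\tau,R)\,d\tau .
$$
The choice $R=\infty$ proves (15) for $b\le1$, and $R=b/2$ proves (16). The times with $|Y_\tau|>b/2$ contribute at most $Cb^{-5/4}$ to the integral in (15), which settles the case $b\ge1$.

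For (17), Girsanov's theorem gives a measure $\mathbb Q$ under which $\tilde Y=Y+\int_0^\cdot w$ has the law of $Y$ on $[0,\tau]$. Moreover $\|d\mathbb P/d\mathbb Q\|_{L^{11/2}(\mathbb Q)}\le\exp(9\tau/400)$. By Hölder's inequality,
$$
\mathbb E\big[|\tilde Y_\tau|^{-9/4}\mathbf 1_{|\tilde Y_\tau|\le R}\big]\le\exp(9\tau/400)\,E(\tau,R)^{9/11}.
$$
For $\tau\le1$ take $R=\infty$. For $\tau\ge1$ take $R=\tau/2$. The right side then decays exponentially, and the event $|\tilde Y_\tau|>\tau/2$ contributes $O(\tau^{-9/4})$. ∎

**Lemma 12.** *Let $W$ be a two-sided Brownian motion and $Y_{st}=W_{st}+\tau e$. For $M\ge2$ put $P_M=\{(s,t):s<0<t,\ \tau<M\}$. Then*
$$
\Big\|\iint_{P_M}|Y_{st}|^{-2}ds\,dt\Big\|_2\lesssim\log M.\tag{18}
$$
*Define*
$$
\Phi^M=\iint_{P_M}\frac{Y_{st}}{|Y_{st}|^3}\,ds\,dt,\qquad\mathsf f^M=\mathbb E\big[\Phi^M\,\big|\,(W_s)_{s\le0}\big]-\mathbb E\Phi^M .
$$
*Then $\mathsf f^M$ converges in $L^2(\mathbb P)$ to a limit $\mathsf f$ as $M\to\infty$. We set $\sigma^2=\mathbb E|\mathsf f|^2$. Neither $\sigma^2$ nor $\mathbb E|\mathsf f^M|^2$ depends on $e$.*

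*Proof.* Hölder's inequality in $\tau$ and (15) give
$$
\Big\|\int_b^{2b}|Y_\tau|^{-2}d\tau\Big\|_2\lesssim\min(1,b^{-1}).
$$
A pair in $P_M$ with $\tau\in[b,2b]$ has $s\in[-2b,0]$. By Minkowski's inequality in $s$, such pairs contribute $O(\min(b,1))$ to (18). Summing over dyadic $b$ proves (18).

Now let $b\ge2$ and $\tau\in[b,2b]$. The map $y\mapsto y/|y|^3$ is $Cb^{-3}$-Lipschitz on $\{|y|\ge b/2\}$. Therefore
$$
\Big|\frac{Y_{st}}{|Y_{st}|^3}-\frac e{\tau^2}\Big|\lesssim\frac{|W_{st}|}{b^3}+b^{1/4}|Y_{st}|^{-9/4}\mathbf 1_{|Y_{st}|\le b/2}.
$$
By Minkowski's inequality and (16), for $b\le b'\le2b$ the variable $\Phi^{b'}-\Phi^b$ is within $O(b^{-1/2})$ of a deterministic vector in $L^2(\mathbb P)$. This bound is summable over dyadic $b$. So $\Phi^M-\mathbb E\Phi^M$ is Cauchy in $L^2(\mathbb P)$, and hence so is $\mathsf f^M$. The last assertion follows from rotation invariance. ∎
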